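# Coresets for $k$-Means with Arbitrary Points: Optimal Bounds in Terms of Clusterability and Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

A coreset for $k$-means is a weighted point set that reproduces the cost of every choice of $k$ centers within a factor $1\pm\varepsilon$. Its optimal worst-case size is $\tilde\Theta(k\varepsilon^{-2}\min\{\sqrt k,\varepsilon^{-2}\})$. On cost-stable inputs, $\tilde\Theta(k/\varepsilon^2)$ is optimal among coresets made of input points.

We show that on well-clusterable data, arbitrary points remove the product of $k$ and $1/\varepsilon^2$. Let $\kappa$ be the number of centers that must be given up before the optimal cost doubles. Every input has an efficiently computable coreset of size
$$2k+\tilde O\big(\min\{k\sqrt\kappa\,\varepsilon^{-2},\ \kappa\,\varepsilon^{-4}\}\big),$$
and this is optimal up to polylogarithmic factors for all $k\ge14$, $\kappa$ and $\varepsilon$. In particular, $2k+\tilde O(\varepsilon^{-4})$ points suffice for stable inputs.

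Our lower bound method also determines the dependence on the dimension once $d\ge C\log(k/\varepsilon)$. The optimal worst-case size is then $\tilde\Theta(k\varepsilon^{-2}\min\{d,\sqrt k,\varepsilon^{-2}\})$ for $k$-means and $\tilde\Theta(k\varepsilon^{-2}\min\{\sqrt d,k^{1/3},\varepsilon^{-1}\})$ for $k$-median. The lower bounds allow arbitrary points, and even negative weights of quasi-polynomial magnitude.

## 1 Introduction

Coresets let a clustering algorithm work on a short summary in place of the data. Summaries can be merged, so their size also governs the memory of streaming algorithms and the communication of distributed ones [HM04].

**Euclidean $k$-means.** For a finite multiset $P\subset\mathbb R^d$ and a set $S$ of centers, let $\mathrm{cost}(P,S)=\sum_{p\in P}\min_{s\in S}\|p-s\|^2$. Let $\mathrm{OPT}_j$ be the least cost achievable with $j$ centers. An $\varepsilon$-coreset is a weighted set whose cost lies in $(1\pm\varepsilon)\,\mathrm{cost}(P,S)$ whenever $|S|\le k$. Its points need not belong to $P$.

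**Optimal coreset bounds.** Size $\tilde O(k\varepsilon^{-2}\min\{\sqrt k,\varepsilon^{-2}\})$ always suffices [CLSS22, CLSSS22]. In unrestricted dimension this is tight, both for subsets of the input [HLW24, HHLX26] and for arbitrary points with nonnegative weights [PSS26].

Bansal, Cohen-Addad, Prabhu, Saulpic and Schwiegelshohn [BCPSS24] proved that Sensitivity Sampling attains this bound, and asked whether well-clusterable data is easier to compress. An input is *$\beta$-stable* if $\mathrm{OPT}_{k-1}\ge(1+\beta)\mathrm{OPT}_k$ [ORSS12]. For constant $\beta$ they obtained size $\tilde O(k/\varepsilon^2)$, with a matching lower bound for subsets. They also showed that $k$ non-input points and an additive offset suffice when $\beta>512\varepsilon^{-2}$. What non-input points achieve for moderate $\beta$ remained unknown, as did the right notion of clusterability for inputs that are not stable.

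**Question 1.** *How small can a coreset be, as a function of how well the data clusters?*

The known tight lower bounds also rely on high dimension and on nonnegative weights. In $\mathbb R^d$ the upper bound is $\tilde O(kd/\varepsilon^2)$ [CSS21], while the lower bound of Huang, Huang, Huang and Wu [HHHW23] for small $d$ is $\Omega(kd+k/\varepsilon)$.

**Question 2.** *What is the optimal size in a given dimension, and can negative weights reduce it?*

### 1.1 Our Results

We measure clusterability by a quantity that is defined for every input.

**Definition 1.1.** The *redundancy* of $P$ is $\kappa(P)=\min\{j\ge1:\mathrm{OPT}_{k-j}\ge2\,\mathrm{OPT}_k\}$, where $\mathrm{OPT}_0=\infty$.

Thus $1\le\kappa\le k$, and $\kappa$ is small when $k$ is near the elbow of the cost curve. A $\beta$-stable input has $\kappa=O(1+1/\beta)$ (Lemma 2.1). Small redundancy is a much weaker condition than stability: one superfluous center destroys stability, but can leave $\kappa=2$.

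**Theorem 1.** *There is a polynomial-time algorithm that, given $P$, $k\ge2$ and $\varepsilon\in(0,1/2)$, returns with probability at least $0.9$ an $\varepsilon$-coreset of size*
$$2k+O\big(\min\{k\sqrt\kappa\,\varepsilon^{-2},\ \kappa\,\varepsilon^{-4}\}\log^5(k/\varepsilon)\big),\qquad\kappa=\kappa(P).$$
*The weights are nonnegative, there is no offset, and all but $2k$ of the points are input points.*

The algorithm is not told $\kappa$. At $\kappa=k$ the theorem gives the worst-case bound. For constant $\beta$ it gives $2k+\tilde O(\min\{k\varepsilon^{-2},\varepsilon^{-4}\})$. For example, at $\varepsilon=k^{-1/5}$ every stable input has a coreset of $(2+o(1))k$ points, whereas subsets can need $\Omega(k^{7/5})$.

The bound is optimal throughout. The next two theorems hold for all nonnegative coresets, with $W=O(1)$. They also hold for coresets with negative weights whose *magnitude*, a normalized sum of absolute weights (Section 1.3), is at most $W$. In both, $\tilde\Omega$ hides a power of $\log(kW/\varepsilon)$.

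**Theorem 2.** *For all $k\ge14$, $1\le\kappa\le k$ and $\varepsilon\in(0,1/2)$, some input of redundancy at most $\kappa$ requires $\varepsilon$-coresets of size*
$$\tilde\Omega\big(k+\min\{k\sqrt\kappa\,\varepsilon^{-2},\ \kappa\,\varepsilon^{-4}\}\big).$$
*For $\kappa=1$, the input can be taken $\beta$-stable for any constant $\beta$.*

Our answer to Question 2 covers $(k,z)$-clustering, in which distances are raised to a fixed real power $z\ge1$.

**Theorem 3.** *For all $k\ge5$, $\varepsilon\in(0,1/2)$ and $d\ge C_z\log(kW/\varepsilon)$, some input in $\mathbb R^d$ requires $\varepsilon$-coresets of size*
$$\tilde\Omega\Big(\frac k{\varepsilon^2}\max_{1\le r\le1/\varepsilon}\min\{k/r^2,\ d\,r^{z-2},\ r^z\}\Big).$$
*This is $\tilde\Omega(k\varepsilon^{-2}\min\{d,\sqrt k,\varepsilon^{-2}\})$ for $k$-means and $\tilde\Omega(k\varepsilon^{-2}\min\{\sqrt d,k^{1/3},\varepsilon^{-1}\})$ for $k$-median.*

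Both special cases are tight. For $k$-means, Sensitivity Sampling attains the bound by Theorems 1 and 4 of [BCPSS24]. It is therefore worst-case optimal in every dimension above logarithmic. For $k$-median, the bounds $\tilde O(k^{4/3}\varepsilon^{-2})$ and $\tilde O(k\varepsilon^{-3})$ are in [CLSSS22, CLSS22], and $\tilde O(k\sqrt d\,\varepsilon^{-2})$ is obtained in the proof of Theorem 6.1 of [PSS26].

Theorem 2 shows optimality over the class of inputs with a given redundancy, not on each individual input. We do not treat sublogarithmic dimension or signed weights of unbounded magnitude, and we have not optimized the logarithms.

### 1.2 Related Work and Technical Overview

| Inputs | Coresets | Upper bound | Lower bound | Reference |
|---|---|---|---|---|
| all | nonnegative | $k\varepsilon^{-2}\min\{\sqrt k,\varepsilon^{-2}\}$ | same | [CLSSS22, PSS26] |
| $\Omega(1)$-stable | subsets | $k\varepsilon^{-2}$ | same | [BCPSS24] |
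| in $\mathbb R^d$, small $d$ | subsets | $kd\varepsilon^{-2}$ | $kd+k\varepsilon^{-1}$ | [CSS21, HHHW23] |
| redundancy $\le\kappa$ | nonnegative or signed | $k+\min\{k\sqrt\kappa\varepsilon^{-2},\kappa\varepsilon^{-4}\}$ | same | Theorems 1, 2 |
| in $\mathbb R^d$, $d\gtrsim\log(k/\varepsilon)$ | nonnegative or signed | $k\varepsilon^{-2}\min\{d,\sqrt k,\varepsilon^{-2}\}$ | same | Theorem 3 |

*Table 1: Coreset sizes for $k$-means, without polylogarithmic factors.*

**The upper bound.** A subset coreset spends $\varepsilon^{-2}$ points per cluster just to locate the cluster's mean. Two non-input points reproduce the weight, mean and cost of a cluster exactly, and this suffices while a single center serves it. A query of cost $\Gamma\cdot\mathrm{OPT}_k$ can split the central parts of only $O(\kappa\Gamma)$ clusters.

Two difficulties remain. First, exact moments must be combined with sampling without creating negative weights. We hold back a small fraction of each cluster's central part and use it to absorb the sampling error. Second, the other centers, possibly almost $k$ of them, still move and still serve outlying points. We build nets that charge each center for its squared displacement, so that a center that barely moves costs nothing.

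The sampling distribution follows [LS10, FL11, BCPSS24], and the chaining analysis follows [CLSS22, CLSSS22, BCPSS24]. In particular, putting cluster centers into a subspace to shrink a net is an idea from that line of work. Exact moment summaries appear in [FSS20, BCPSS24]. Two-point summaries preserving weight and cost appear in [HHLX26, PSS26]. That stable inputs have few expensive clusters was exploited in [ABS10].

**The lower bound.** Our point configuration has the shape used in [HLW24, HHLX26, HLW26], and it stores random signs in Walsh coefficients as in [LWW21, HLW26]. The analysis is different. A direct counting argument loses a factor $d$, since a coreset point has $d$ coordinates. Prabhu, Schwiegelshohn and Shyam [PSS26] handle arbitrary points by showing that most of the weight lies near the data. Negative weights obstruct that route.

We draw centers from a Gaussian with a high-frequency ripple in each coordinate, in the spirit of [BRST21]. Wherever a point is placed, it responds to only logarithmically many of these coordinates. Polynomial interpolation, as in Pisier's bound on Rademacher projections [Pis80], then shows that a coreset must reproduce the input's first-order responses. These responses reveal the random signs, yet they depend on only $O(\log^2(kW/\varepsilon))$ bits of each coreset point.

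### 1.3 Notation and Definitions

We write $X\lesssim Y$ for $X=O(Y)$. Logarithms without a base are natural.

**Definition 1.2.** An *$\varepsilon$-coreset of size $m$* for $P$ consists of points $q_1,\dots,q_m$, real weights $w_l$ and a real offset $\Delta$ such that, for every nonempty $S$ with $|S|\le k$,
$$\Big|\Delta+\sum_lw_l\,\mathrm{cost}(q_l,S)-\mathrm{cost}(P,S)\Big|\le\varepsilon\,\mathrm{cost}(P,S).$$
It is *nonnegative* if all $w_l\ge0$ and $\Delta\ge0$. Its *magnitude* is
$$\frac1{|P|}\sum_l|w_l|\Big(1+\frac{\mathrm{dist}(q_l,P)}{\mathrm{diam}(P)}\Big)^z.$$

A nonnegative coreset has magnitude at most $2^{z+1}$. Indeed, a single center tending to infinity gives $\sum w_l\le2|P|$. A single center at $p_0\in P$ gives $\sum w_l\|q_l-p_0\|^z\le2|P|\,\mathrm{diam}(P)^z$.

Standard inequalities are collected in Appendix A.

## 2 The Algorithm and Its Analysis

We prove error $O(\varepsilon)$ for $\varepsilon$ below a small constant. Rescaling $\varepsilon$ then gives Theorem 1. If $P$ has at most $k$ distinct points we return them, so assume otherwise. Below, $C'$ is a large constant and $C$ is large compared with $C'$.

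**Algorithm 1.**

1. Compute an $O(1)$-approximate solution $A=\{a_1,\dots,a_k\}$ [KMNPSW04] with nonempty Voronoi clusters $C_i$. Scale so that $\mathrm{cost}(P,A)=1$. Put $r_p=\|p-a_i\|$ for $p\in C_i$, and $D_i=\min_{j\ne i}\|a_i-a_j\|$.

2. Let $\hat\kappa$ be the least positive integer such that at most $3\hat\kappa$ clusters have $|C_i|D_i^2<1/\hat\kappa$. Call these clusters *irregular* and the others *regular*. Set
$$Q=\min\{k/\sqrt{\hat\kappa},\varepsilon^{-2}\},\qquad n=\lceil C\hat\kappa Q\varepsilon^{-2}\log^5(k/\varepsilon)\rceil,\qquad\zeta=C'\sqrt{\log(2k)/n}.$$

3. The *core* of a regular cluster is $I_i=\{p\in C_i:r_p\le D_i/16\}$. Irregular clusters have empty cores. For a nonempty core with centroid $\bar a_i$, put
$$u_i=\mathrm{cost}(I_i,\{a_i\}),\qquad v_i=\mathrm{cost}(I_i,\{\bar a_i\}),\qquad\eta_i=\min\{1,\zeta/\sqrt{u_i}\}.$$
Let $\theta_p=1-\eta_i$ for $p\in I_i$, and $\theta_p=1$ outside the cores.

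4. For $p\in C_i$ define, reading $0/0$ as $0$,
$$\sigma_p=r_p^2+\frac1{k|C_i|}+\frac{\mathbf 1[C_i\text{ irregular}]}{\hat\kappa|C_i|}+\mathbf 1[p\in I_i]\,u_i\Big(\frac{\|p-\bar a_i\|^2}{v_i}+\frac1{|I_i|}\Big).$$
Let $\Sigma=\sum_p\sigma_p$, so $\Sigma\le7$. Draw $q_1,\dots,q_n$ independently with probabilities $\sigma_p/\Sigma$. Give $q_l$ the weight $w_l=\theta_{q_l}\Sigma/(n\sigma_{q_l})$.

5. For each nonempty core, consider the sums of $1$, $p-\bar a_i$ and $\|p-\bar a_i\|^2$ over $I_i$. Let $\mu_0,\mu_1,\mu_2$ be these sums minus their weighted counterparts over the sample in $I_i$. Add the two *repair points*
$$\bar a_i\pm\sqrt{\mu_2/\mu_0}\;e\qquad\text{with weights}\qquad\tfrac12\big(\mu_0\pm\|\mu_1\|\sqrt{\mu_0/\mu_2}\big),$$
where $e$ is a unit vector with $\mu_1=\|\mu_1\|e$. If $v_i=0$, add $\bar a_i$ with weight $\mu_0$ instead.

The output $\Omega$ has at most $n+2k$ points. Step 5 makes it agree with each core in all three sums.

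### 2.1 Roadmap of the Analysis

Section 2.2 shows that $\hat\kappa=O(\kappa)$ and that a query disturbs few clusters. Section 2.3 shows that the repair step is valid and reduces the error to one empirical process. Section 2.4 constructs nets for this process, and Section 2.5 applies chaining.

### 2.2 Classifying Clusters and Centers

The open balls $B(a_i,D_i/2)$ are pairwise disjoint. For a query $S$, put
$$\rho_i=\mathrm{dist}(a_i,S),\qquad\Gamma(S)=1+\sum_i|C_i|\rho_i^2.$$
Summing $\rho_i^2\le2\,\mathrm{cost}(p,S)+2r_p^2$ over all points gives
$$\sum_i|C_i|\rho_i^2\le2\,\mathrm{cost}(P,S)+2\,\mathrm{cost}(P,A).\tag{1}$$
Hence $\Gamma(S)\lesssim\mathrm{cost}(P,S)$ whenever $|S|\le k$.

**Lemma 2.1.** *We have $\hat\kappa=O(\kappa(P))$. If $P$ is $\beta$-stable, then $\kappa(P)\le4+24/\beta$.*

*Proof.* Join each center of a solution to a nearest other center. Each component of this graph has at most one cycle, so the graph is 3-colorable. From any $3j$ centers we can therefore delete $j$ whose chosen neighbors all survive.

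First consider an optimal solution, whose centers are centroids. Moving $C_i$ to its neighbor then costs exactly $|C_i|D_i^2$ more. Suppose $\mathrm{OPT}_{k-j}\ge(1+\beta)\mathrm{OPT}_k$. By the deletion argument, fewer than $3j$ clusters have $|C_i|D_i^2<\beta\,\mathrm{OPT}_k/j$. A set of $k-j'$ centers misses at least $j'$ of the disjoint balls, so (1) gives
$$\mathrm{OPT}_{k-j'}\ge\Big(\frac{\beta(j'-3j)}{8j}-1\Big)\mathrm{OPT}_k.\tag{2}$$
The case $j=1$ proves the second claim.

Now take the solution $A$ of the algorithm. By (2) with $j=\kappa(P)$ and $\beta=1$, some $j'=O(\kappa(P))$ satisfies $3j'\ge k$ or $\mathrm{OPT}_{k-j'}>4\,\mathrm{cost}(P,A)=4$. In the first case $\hat\kappa\le j'$ trivially. In the second case, suppose $3j'$ clusters had $|C_i|D_i^2<1/j'$. Deleting $j'$ of their centers as above would give cost at most $2+2=4$, a contradiction. So again $\hat\kappa\le j'$. ∎

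The claimed size follows. In the rest of Section 2 we write $\kappa$ for $\hat\kappa$. Since $\kappa\le k$, we have $Q\ge1$.

**Definition 2.2.** A regular cluster $C_i$ is *clean* for $S$ if $\rho_i\le D_i/4$ and $B(a_i,D_i/2)$ contains exactly one center. That center is denoted $s_i$. All other clusters are *unclean*, and all other centers are *free*.

**Lemma 2.3.** *Let $|S|\le k$. There are $O(\kappa\Gamma(S))$ unclean clusters and free centers, and*
$$\sum_{C_i\text{ regular}}\rho_i^2/D_i^2\le\kappa\Gamma(S).$$
*If $C_i$ is clean, then $s_i$ is a nearest center for every point within distance $D_i/8$ of $a_i$.*

*Proof.* The displayed bound follows from $1/D_i^2\le\kappa|C_i|$. So the number $b$ of clusters that are irregular or have $\rho_i>D_i/4$ is at most $3\kappa+16\kappa\Gamma(S)$. Each of the other $k-b$ balls contains a center, so at most $b$ of them contain more than one. There are thus at most $2b$ unclean clusters, and at most $2b$ free centers.

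For the last claim, such a point is within $3D_i/8$ of $s_i$ and at least $3D_i/8$ from every other center. ∎

### 2.3 Good Properties of the Sample

Let $Z=1+\max_i\sum_{q_l\in C_i}w_l/|C_i|$.

**Lemma 2.4.** *We have $\mathbb EZ=O(1)$. With probability at least $0.99$ the following event $\mathcal E$ holds.*

1. *For every $i$, the sample weight in $C_i\setminus I_i$ is within $\varepsilon|C_i|$ of $|C_i\setminus I_i|$.*
2. *For every nonempty core, the repair points are well defined and have nonnegative weights with sum at most $2\eta_i|I_i|$. They lie within distance $2\sqrt{u_i/|I_i|}\le D_i/8$ of $a_i$.*

*Proof.* A point of $C_i\setminus I_i$ has $\sigma_p\ge1/(256\kappa|C_i|)$, and hence weight $O(\kappa|C_i|/n)$. Item 1 follows from Fact A.1 and a union bound.

Consider a core with $\eta_i<1$, and let $g$ be one of the functions
$$\frac1{|I_i|},\qquad\frac{p-\bar a_i}{\sqrt{|I_i|v_i}},\qquad\frac{\|p-\bar a_i\|^2}{v_i}$$
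on $I_i$. Then $\|g(p)\|\le\sigma_p/u_i$ and $\sum_{p\in I_i}\|g(p)\|\le1$. In the unbiased estimate of $\sum_{I_i}g$, each draw therefore contributes at most $7/(nu_i)$ in norm, and the total variance is at most $7/(nu_i)$. Since $\eta_i^2nu_i=C'^2\log(2k)$, Fact A.1 shows that all these estimates err by at most $\eta_i/10$ with the required probability. It follows that
$$\mu_0=(1\pm0.1)\eta_i|I_i|,\qquad\mu_2=(1\pm0.1)\eta_iv_i,\qquad\|\mu_1\|\le0.1\,\eta_i\sqrt{|I_i|v_i}.$$
These relations hold trivially when $\eta_i=1$. They give $\|\mu_1\|^2\le\mu_0\mu_2$, so the weights are nonnegative. The distance bound follows from $u_i/|I_i|=\|\bar a_i-a_i\|^2+v_i/|I_i|$ and Cauchy–Schwarz.

Finally, put $\lambda=\log(2k)$. The estimates above show that every draw from $C_i$ has weight at most $|C_i|/\lambda$. The total weight in $C_i$ has mean at most $|C_i|$. Using $e^x\le1+2x$ on $[0,1]$, we get $\mathbb E\exp(\lambda\sum_{q_l\in C_i}w_l/|C_i|)\le e^{2\lambda}$. Hence $\mathbb EZ\le4$. ∎

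Put $\ell_p=\sqrt{\sigma_p}$, so $\ell_p\ge r_p$. For $p\in C_i$ let $h_S(p)=\mathrm{cost}(p,S)-\rho_i^2$. The triangle inequality gives
$$|h_S(p)|\le r_p^2+2r_p\rho_i.\tag{3}$$
We use the same notation, and (3), for the repair points of $C_i$.

Call an input point $p\in C_i$ *far* if $\rho_i>\ell_p/\varepsilon$. Call it *active* if it is neither far nor in the core of a clean cluster. Let $f_S=h_S$ on active points and $f_S=0$ elsewhere, and define
$$\mathrm{err}(S)=\sum_lw_lf_S(q_l)-\sum_{p\in P}\theta_pf_S(p).$$

**Lemma 2.5.** *On $\mathcal E$, every $S$ with $|S|\le k$ satisfies*
$$|\mathrm{cost}(\Omega,S)-\mathrm{cost}(P,S)|\le|\mathrm{err}(S)|+O(\varepsilon Z\,\Gamma(S)).$$

*Proof.* In a clean cluster, $s_i$ serves the core and the repair points. The cost to a single center is determined by the three matched sums, so clean cores cause no error.

Elsewhere write the cost as $\rho_i^2+h_S$. The term $\rho_i^2$ causes no error on cores, whose weights are exact. Outside the cores it causes total error at most $\varepsilon\Gamma(S)$.

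For the term $h_S$, split the unit weight of each input point into $\theta_p$ and $1-\theta_p$. Let $U$ be the set of unclean clusters with nonempty cores. By (3) and Lemma 2.4, the parts $1-\theta_p$ and the repair points contribute, in absolute value,
$$\lesssim\sum_{i\in U}\eta_i\big(u_i+\sqrt{u_i|I_i|}\,\rho_i\big)\le\zeta\sum_{i\in U}\big(\sqrt{u_i}+\sqrt{|C_i|}\,\rho_i\big)\le\zeta\sqrt{2|U|\Gamma(S)}\lesssim\varepsilon\Gamma(S).$$
The last step uses Lemma 2.3 and $\zeta\sqrt\kappa\le\varepsilon$.

Far points have $|h_S|\le3\varepsilon\rho_i^2$. They contribute $O(\varepsilon Z\Gamma(S))$ in the input and the sample together. What remains is $\mathrm{err}(S)$. ∎

### 2.4 Bounding the Net Size

For $t\ge1$, let $\mathcal S_t$ be the set of queries with $|S|\le k$ and $t\le\Gamma(S)<2t$. We use the perceptron covering argument (compare [Zha02]).

**Claim 2.6.** *Let $e_1,\dots,e_n$ be unit vectors, let $y$ be a vector, and let $\delta>0$. There is a sum $y'$ of at most $\|y\|^2/\delta^2$ terms $\pm\delta e_l$ such that $|\langle y-y',e_l\rangle|\le\delta$ for all $l$.*

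*Proof.* Start from $y'=0$. While some $l$ violates the bound, add $\pm\delta e_l$ with the sign of the violation. Each step lowers $\|y-y'\|^2$ by more than $\delta^2$. ∎

**Lemma 2.7.** *Fix the sample, $1\le t\le\varepsilon^{-2}$ and $\alpha\in[\varepsilon,1]$. Each $S\in\mathcal S_t$ has a code of $O(\kappa tQ\alpha^{-2}\log(k/\varepsilon))$ bits that determines $f_S(q)$, for every sample point $q\in C_i$, up to an error $O(\alpha\ell_q(\ell_q+\rho_i))$.*

*Proof.* We may assume that $\alpha$ is below a small constant. Put $\gamma=\alpha/\sqrt Q$ and $\nu=\alpha\varepsilon$, so $\nu\le\gamma$. An *entry* is a string of $O(\log(k/\varepsilon))$ bits. We use $O(\kappa tQ/\alpha^2)$ entries.

*Active points.* List the unclean clusters and the number of far sample points in each. The far points of a cluster are those with the smallest $\ell_q$. In a clean cluster, points outside the core have $\ell_q>D_i/16\ge\rho_i/4$ and are not far. So this list identifies the active sample points. From now on $q\in C_i$ is active.

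*The distances $\rho_i$.* For an unclean cluster with an active sample point, record $\rho_i$ rounded down to a multiple of $\varepsilon\min\ell_q$, the minimum being over its active sample points. This leaves $O(\varepsilon^{-2})$ possible values. For a clean cluster, round $\rho_i/D_i$ down to a multiple of $\alpha$ and record only the nonzero results. By Lemma 2.3 there are $O(\kappa t/\alpha^2)$ of them. In both cases $\rho_i$ is known up to $O(\alpha\ell_q)$. It remains to estimate $\mathrm{cost}(q,S)$.

*High clusters.* If $Q=\varepsilon^{-2}$, let $H=\emptyset$. Otherwise record $H=\{i:|C_i|\rho_i^2\ge Q/k\}$, which has size at most $2t\sqrt\kappa$. In both cases
$$k|H|\lesssim\kappa tQ,\qquad\text{and}\qquad\rho_i\le\sqrt Q\,\ell_q\ \text{ if }i\notin H.\tag{4}$$
The second bound holds because $q$ is not far in the first case, and because $\ell_q^2\ge1/(k|C_i|)$ in the second.

*Anchors and scales.* For each center $s$, let $a(s)$ be a nearest point of $A$ and put $y_s=s-a(s)$. We assign a scale $\lambda_s\ge\|y_s\|$ as follows.

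- The center $s_j$ of a clean cluster has $a(s_j)=a_j$, and we set $\lambda_{s_j}=D_j$.
- For a free center, $\lambda_s$ is the least number that is at least $\|y_s\|$ and has the form $2^b\ell_{q_l}$, with $l\le n$ and $0\le b\le b_0:=\lceil\log_2(4/\varepsilon)\rceil$. We record $a(s)$ and $\lambda_s$. If there is no such number, we discard $s$.

When decoding $q$, we ignore free centers with $\lambda_s>2^{b_0}\ell_q$. An ignored or discarded center has $\|y_s\|>4\ell_q/\varepsilon$. Then $\|q-s\|\ge\|y_s\|-\ell_q>\ell_q+\rho_i$, so $s$ is not nearest to $q$.

For every other center, put $E=\|q-s\|+\ell_q$. We claim that
$$\lambda_s\lesssim E\qquad\text{and}\qquad\|q-a(s)\|\lesssim E.\tag{5}$$
For a free center, $\lambda_s\le\max\{\ell_q,2\|y_s\|\}$ and $\|y_s\|\le\|s-a_i\|\le E$. For $s=s_j$ with $j=i$, the point $q$ is outside the core, so $\ell_q>D_j/16$. For $s=s_j$ with $j\ne i$, the Voronoi property gives $\|q-a_j\|\ge D_j/2$, so $\|q-s_j\|\ge D_j/4$. This proves the first bound, and the second follows from it. Lemma 2.3 also gives
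$$\sum_s\|y_s\|^2/\lambda_s^2\lesssim\kappa t.\tag{6}$$

*Encoding the centers.* Let $V_s=\mathrm{span}\{a_j-a(s):j\in H\}$. We record three things for each $s$.

1. The projection of $y_s$ onto $V_s$, up to an error $\nu\lambda_s$. This takes $O(k|H|)$ entries in total.
2. The approximation that Claim 2.6 gives for the projection of $y_s$ onto $V_s^\perp$. Here $\delta=\gamma\lambda_s$, and the unit vectors are the normalized nonzero projections of the $q_l-a(s)$ onto $V_s^\perp$. By (6), this takes $O(\kappa t/\gamma^2)$ entries in total.
3. The ratio $\|y_s\|/\lambda_s$ rounded down to a multiple of $\nu$, if the result is nonzero. This takes $O(\min\{k,\kappa t/\nu^2\})$ entries.

Each count is $O(\kappa tQ/\alpha^2)$. For the third, use $k\le\kappa Q$ when $Q=k/\sqrt\kappa$, and $\nu=\gamma$ when $Q=\varepsilon^{-2}$.

*Decoding.* We have $\|q-s\|^2=\|q-a(s)\|^2-2\langle y_s,q-a(s)\rangle+\|y_s\|^2$. By (5), the code determines this quantity up to
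$$O\big(\gamma E\cdot\mathrm{dist}(q-a(s),V_s)+\nu E^2\big).\tag{7}$$
This error is always $O(\gamma E^2)$, hence at most $E^2/10$. So a center with $\|q-s\|>4(\ell_q+\rho_i)$ receives a larger estimate than the nearest center does.

For the remaining centers, $E\lesssim\ell_q+\rho_i$. If $i\notin H$, then (4) bounds (7) by $O(\alpha\ell_q(\ell_q+\rho_i))$. If $i\in H$, the same bound follows from $\mathrm{dist}(q-a(s),V_s)\le\ell_q$ and $\rho_i\le\ell_q/\varepsilon$. The least estimate therefore approximates $\mathrm{cost}(q,S)$ as required. ∎

### 2.5 Symmetrization and Chaining

Let $i(l)$ be the cluster of $q_l$. We have $w_l\ell_{q_l}^2\le7/n$ and $\sum_lw_l\rho_{i(l)}^2\le Z\Gamma(S)$.

If $\Gamma(S)\ge\varepsilon^{-2}$, then (3) and Cauchy–Schwarz give
$$|\mathrm{err}(S)|\lesssim1+\sqrt{Z\Gamma(S)}\lesssim\varepsilon Z\Gamma(S).$$

Now let $t\le\varepsilon^{-2}$ be a power of two. For $S\in\mathcal S_t$,
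$$\sum_lw_l^2\ell_{q_l}^2(\ell_{q_l}+\rho_{i(l)})^2\le\frac{14}n\sum_lw_l\big(\ell_{q_l}^2+\rho_{i(l)}^2\big)\lesssim\frac{tZ}n.$$
So the vectors $(w_lf_S(q_l))_l$ have norm $O(\sqrt{tZ/n})$. Two queries with the same code in Lemma 2.7 give vectors at distance $O(\alpha\sqrt{tZ/n})$. Fact A.2 and $\mathbb EZ=O(1)$ yield
$$\mathbb E\sup_{S\in\mathcal S_t}|\mathrm{err}(S)|\lesssim\varepsilon\sqrt t+t\sqrt{\frac{\kappa Q\log(k/\varepsilon)}n}\,\log\frac1\varepsilon.$$

Divide by $t$ and sum over the $O(\log(1/\varepsilon))$ values of $t$. By the choice of $n$,
$$\mathbb E\sup_S|\mathrm{err}(S)|/\Gamma(S)=O(\varepsilon).$$
Markov's inequality and Lemmas 2.4 and 2.5 show that, with probability at least $0.9$, every query has error $O(\varepsilon\Gamma(S))=O(\varepsilon\,\mathrm{cost}(P,S))$. This proves Theorem 1. ∎

## 3 Lower Bounds

In this section distances are raised to a fixed power $z\ge1$, and constants may depend on $z$. Our instances have positive rational weights, which can be scaled to multiplicities. We derive Theorems 2 and 3 from one construction.

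### 3.1 The Hard Instance

Fix $W\ge2^{z+1}$ and an integer $L\ge C_z\log(kW/\varepsilon)$, with $C_z$ large. Take positive integers $B,G,h$, a power of four $M=2^D$, and a real number $R>0$. Put $K=BG$, and assume
$$B+L\le R^2,\qquad G\le R^z,\qquad\varepsilon R\sqrt M\le L^{-10},\qquad4Kh<k.\tag{8}$$
Set $\omega=L^2$ and $\Lambda=10LR$. Note that $D+1\le L$.

A quantity is *polynomial* if it is at most $(kWL/\varepsilon)^{O(1)}$. It is *negligible* if it is at most a polynomial quantity times $e^{-L/16}$. For $C_z$ large, negligible quantities are smaller than every inverse polynomial that occurs below.

We work in $\mathbb R\times\mathbb R^{B+L}\times\mathbb R^L\times\mathbb R^{D+1}$, which has dimension at most $B+4L$. We call the first factor the *axis* and the second the *cluster block*. Choose unit vectors $b_1,\dots,b_K\in\mathbb R^L$ with pairwise inner products at most $1/2$; random vectors work by Fact A.3. For $u,v\in\{0,1\}^D$ put
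$$\bar v=\frac{(1,v)}{\sqrt{D+1}},\qquad\bar u=\frac{\pi\sqrt{D+1}}\omega\Big(\frac12,u\Big).$$
Then $\|\bar v\|\le1$, $\|\bar u\|\le\pi/L$, and
$$\sin(\omega\langle\bar u,\bar v\rangle)=(-1)^{\langle u,v\rangle}.$$

There are $Gh$ *copies* $c$, divided into $G$ *groups* of $h$ copies each. A *cell* is a triple $e=(c,i,j)$ with $c\in[Gh]$, $i\in[K]$ and $j\in[B]$. It contains the $M$ points
$$p_{e,v}=(c\Lambda,\ Re_j,\ b_i,\ \bar v),\qquad v\in\{0,1\}^D,$$
where $e_j$ is the $j$-th basis vector. Each group has $N=hBK$ cells, and there are $hK^2$ cells in all.

Draw independent uniform signs $\tau_{e,u}$ for all cells $e$ and all $u\in\{0,1\}^D$. Give $p_{e,v}$ the weight $1+\xi_{e,v}/L$, where
$$\xi_{e,v}=M^{-1/2}\sum_u(-1)^{\langle u,v\rangle}\tau_{e,u}.$$
By Hoeffding's inequality, all weights lie in $[1/2,3/2]$ except with negligible probability.

We also allow a set $P_0$ of at most $k$ extra points, each of weight $KM$, and we fix a nonempty set $F_0$ of centers. Both lie on the axis in $[-(k+1)\Lambda,0]$, and they must satisfy
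$$|F_0|\le k-4Kh,\qquad\mathrm{cost}(P_0,F_0)\le NM(LR)^z.\tag{9}$$
Let $P_\tau$ be the whole instance, and let $P_*$ be the instance obtained by setting $\xi=0$.

**Proposition 3.1.** *For some $\tau$, all cell weights lie in $[1/2,3/2]$, and every $\varepsilon$-coreset of $P_\tau$ of magnitude at most $W$ has size $\Omega(hK^2M/L^2)$. The coreset may lie in any Euclidean space containing the instance.*

We may assume that the coreset has at most $hK^2M$ points. The magnitude bound implies that $\sum_l|w_l|(1+\|q_l\|)^z$ is polynomial.

### 3.2 Random Queries and Their Responses

Fix a group $g$ and $u\in\{0,1\}^D$. Let $F_g$ consist of $F_0$ and the points $(c\Lambda,\pm Re_j,0,0)$ for $c\notin g$ and $j\in[B]$. Given vectors $x_{c,i}\in\mathbb R^{B+L}$ for $c\in g$ and $i\in[K]$, the query $S_{g,u}(x)$ consists of $F_g$ and the *pairs*
$$(c\Lambda,\ x_{c,i},\ LRb_i,\ R\bar u),\qquad(c\Lambda,\ -x_{c,i},\ LRb_i,\ -R\bar u).$$
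By (9), it has at most $k$ centers.

Let the $x_{c,i}$ be independent standard Gaussian vectors. For a cell $e=(c,i,j)$ of group $g$, the *response* of a point $q$ is
$$T_{e,u}(q)=\mathbb E\big[\mathrm{cost}(q,S_{g,u}(x))\,\sin(\omega(x_{c,i})_j)\big].$$
We extend $T_{e,u}$ linearly to weighted sets. An offset has response zero.

Call a function of $x$ *axial about $y$* if it depends only on $\langle y,x\rangle$ and $\|x\|$. If $q$ has cluster block $y$, its distance to the nearer point of a pair is an axial function of $x_{c,i}$ about $y$.

**Lemma 3.2.** *Let $x$ be a standard Gaussian vector in $\mathbb R^n$, with $n>L$. If $f$ is axial about $y$, $|f|\le1$ and $y_j^2\le\|y\|^2/2$, then*
$$|\mathbb Ef(x)\sin(\omega x_j)|\le2e^{-L/16}.$$

*Proof.* If $y=0$, replace it by a basis vector other than $e_j$. Let $O,O'$ be independent uniformly random orthogonal maps fixing $y$. Both $f$ and the Gaussian measure are invariant under them. By Cauchy–Schwarz,
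$$\big|\mathbb Ef(x)e^{\mathrm i\omega x_j}\big|^2=\big|\mathbb E_xf(x)\,\mathbb E_Oe^{\mathrm i\omega\langle Oe_j,x\rangle}\big|^2\le\mathbb E_{O,O'}\,e^{-\omega^2\|Oe_j-O'e_j\|^2/2}.$$
The component of $e_j$ orthogonal to $y$ has squared length at least $1/2$. Hence $\|Oe_j-O'e_j\|^2\ge1-\langle\theta,\theta'\rangle$, where $\theta,\theta'$ are independent uniform unit vectors in $y^\perp$. By Fact A.3, the right side above is at most $e^{-\omega^2/4}+e^{-L/8}$. ∎

Conditioning on all pairs but one, we obtain for every point $q$ with cluster block $y$:
$$|T_{(c,i,j),u}(q)|\le2e^{-L/16}\,\mathrm{cost}(q,F_0)\qquad\text{if }y_j^2\le\|y\|^2/2.\tag{10}$$

### 3.3 The Responses of the Input Reveal the Signs

Let $\chi=\dfrac{2z}{\sqrt{2\pi}}\cdot\dfrac{R(LR)^{z-2}}{\omega^2}$.

**Lemma 3.3.** *We have $T_{e,u}(p_{e,v})=-\chi\big((-1)^{\langle u,v\rangle}+O(1/L)\big)$. For $e'\ne e$, the response $T_{e,u}(p_{e',v})$ is negligible.*

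*Proof.* Points in copies outside $g$ are served by $F_g$ whatever $x$ is, so their responses vanish.

Consider $p=p_{(c,i,j),v}$ with $c\in g$, and put $a=\langle\bar u,\bar v\rangle$. Its cost to its own pair, with $x=x_{c,i}$, is
$$\phi_p(x)=\big(A_0+\|x\|^2-2R|x_j+a|\big)^{z/2},$$
where
$$A_0=R^2+(LR-1)^2+\|\bar v\|^2+R^2\|\bar u\|^2=L^2R^2(1+O(1/L)).$$
For another pair of the same copy, $A_0$ is replaced by a number that is at least $A_0+LR$.

By Fact A.3 and $B+L\le R^2$, the following holds except with probability $e^{-L}$ times a polynomial. Every $x_{c,i}$ has all coordinates at most $L/8$ in absolute value, and has squared norm within $LR/8$ of $B+L$. On this event, the own pair is nearer to $p$ than the other pairs of its copy. It is also within distance $2LR<\Lambda$, so it is nearer than all remaining centers.

By Cauchy–Schwarz, replacing $\mathrm{cost}(p,S)$ by $\phi_p(x_{c,i})$ changes every response negligibly. Independence then disposes of cells that belong to other pairs. Inequality (10) disposes of cells with the same pair and a different $j$.

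It remains to compute $\mathbb E\,\phi_p(x)\sin(\omega x_j)$. Condition on the coordinates other than $x_j$, and let $A_1$ be $A_0$ plus the sum of their squares. With $\varphi$ the standard normal density, put
$$\psi(t)=\Big(\big(A_1+t^2-2R|t+a|\big)^{z/2}-A_1^{z/2}\Big)\varphi(t).$$
The base of the power lies between $A_1/2$ and $O(A_1(1+t^2))$, and its derivative is $O(R(1+|t|))$. So for $t\ne-a$, the function $\psi$ and its first three derivatives are bounded by $RA_1^{z/2-1}(2+|t|)^{O(1)}\varphi(t)$. At $t=-a$, the function $\psi$ is continuous and $\psi'$ jumps by $-2zR(A_1+a^2)^{z/2-1}\varphi(a)$.

Integrating by parts three times on each side of $-a$ gives
$$\int\psi(t)\sin(\omega t)\,dt=-\frac{2zR(A_1+a^2)^{z/2-1}\varphi(a)}{\omega^2}\sin(\omega a)+O\Big(\frac{RA_1^{z/2-1}}{\omega^3}\Big).$$
Now $|a|\le\pi/L$ and $\sin(\omega a)=(-1)^{\langle u,v\rangle}$. Averaging over the other coordinates gives $\mathbb E(A_1+a^2)^{z/2-1}=(LR)^{z-2}(1+O(1/L))$, which completes the proof. ∎

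For a weighted set $X$, define the normalized response
$$Y_{e,u}(X)=-\frac L{\chi\sqrt M}\big(T_{e,u}(X)-T_{e,u}(P_*)\big).$$
The variables $\xi_{e,v}$ are uncorrelated with variance one, and $\sum_v(-1)^{\langle u,v\rangle}\xi_{e,v}=\sqrt M\,\tau_{e,u}$. The $O(1/L)$ terms in Lemma 3.3 do not depend on $\tau$. Therefore
$$\mathbb E_\tau|Y_{e,u}(P_\tau)-\tau_{e,u}|=O(1/L).\tag{11}$$

### 3.4 A Coreset Reproduces the Responses

For $t\in[-1/2,1/2]^B$, let $\mu_t$ be the probability measure on $\mathbb R^{B+L}$ with density $\prod_{j\le B}(1+t_j\sin(\omega x_j))$ relative to the Gaussian measure. The sine is odd, so $\|x\|$ has the same law under every $\mu_t$.

**Lemma 3.4.** *Let $f$ be axial about $y$ with $|f|\le1$. Let $J\subseteq[B]$ index the $\min\{B,L\}$ largest of $|y_1|,\dots,|y_B|$. Let $t^J$ agree with $t$ on $J$ and vanish elsewhere. Then $|\mathbb E_{\mu_t}f-\mathbb E_{\mu_{t^J}}f|$ is negligible.*

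*Proof.* Set the coordinates $t_j$ with $j\notin J$ to zero one at a time. A step changes the expectation by $t_j\,\mathbb Ef(x)\sin(\omega x_j)$, where $x_j$ is Gaussian and the other coordinates have their current laws.

Each of these laws is an equal mixture of the Gaussian and another probability law. Reveal which component each coordinate is drawn from. Except with probability $2^{-L}$, some $j'\in J$ is drawn from the Gaussian. Condition on all coordinates other than $j$, $j'$ and the last $L$. The remaining function is axial on $L+2$ Gaussian coordinates, and $y_j^2\le y_{j'}^2$. Lemma 3.2 bounds its contribution. There are at most $B$ steps. ∎

**Lemma 3.5.** *Suppose all cell weights lie in $[1/2,3/2]$, and let $\Omega$ be an $\varepsilon$-coreset of $P_\tau$ of magnitude at most $W$. For every $g$ and $u$,*
$$\frac1N\sum_{e\text{ in }g}|Y_{e,u}(\Omega)-Y_{e,u}(P_\tau)|=O(1/L).$$

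*Proof.* Let $s_e$ be the sign of $T_{e,u}(P_\tau)-T_{e,u}(\Omega)$. For real $|\rho|\le1/2$, draw the $x_{c,i}$ independently from $\mu_t$ with $t_j=\rho\,s_{(c,i,j)}$. Let $E(\rho)$ be the expected true cost of $S_{g,u}(x)$ minus the expected estimate given by $\Omega$. This is a polynomial of degree at most $N$, and
$$E'(0)=\sum_{e\text{ in }g}|T_{e,u}(P_\tau)-T_{e,u}(\Omega)|.$$
Points of the group $g$ have expected cost $O((LR)^z)$, and points of other groups have cost $O(1)$. By $G\le R^z$, (9) and the coreset guarantee,
$$|E(\rho)|\lesssim\varepsilon NM(LR)^z.$$

We show that $E$ is negligibly close to a polynomial of degree $L$ on $[-r,r]$, where $r=1/(8L)$. Fix a point $q$ of the input or the coreset. Let $\pi_{c,i}(\rho,s)$ be the probability that its cost to the pair $(c,i)$ is at most $s$. Then
$$\mathbb E_\rho\,\mathrm{cost}(q,S)=\int_0^{\mathrm{cost}(q,F_g)}\prod_{c,i}\big(1-\pi_{c,i}(\rho,s)\big)\,ds.$$
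Define $\tilde\pi_{c,i}$ in the same way with $t^J$ in place of $t$, where $J$ is given by the cluster block of $q$. By Lemma 3.4, substituting $\tilde\pi$ for $\pi$ changes the integrand negligibly.

The function $\tilde\pi_{c,i}$ is a polynomial in $\rho$, so it extends to complex $\rho$. For $|\rho|\le2r$, the density $\prod_{j\in J}(1+t_j\sin(\omega x_j))$ is within $e^{1/4}-1<1$ of $1$. Hence
$$|\tilde\pi_{c,i}(\rho,s)-\pi_{c,i}(0,s)|\le\pi_{c,i}(0,s),\qquad\text{and so}\qquad|1-\tilde\pi_{c,i}(\rho,s)|\le1.$$
The modified integral is thus bounded by $\mathrm{cost}(q,F_g)$ on this disc. By Cauchy's estimates, its Taylor polynomial of degree $L$ approximates it within $2^{-L}\mathrm{cost}(q,F_g)$ on $[-r,r]$. Summing over all $q$ with their weights, and using the magnitude bound, gives the desired polynomial $E_0$.

Apply Fact A.4 to $E_0$ and to $E-E_0$. The second contributes a negligible amount, so
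$$E'(0)\lesssim L^2\varepsilon NM(LR)^z.$$
Multiplying by $L/(\chi\sqrt M\,N)$ gives $O(L^9\varepsilon R\sqrt M)$, which is $O(1/L)$ by (8). ∎

### 3.5 Compressing a Coreset

**Lemma 3.6.** *There is a family of $\exp(O(mL^2))$ vectors, independent of $\tau$, with the following property. For every $\Omega$ of size at most $m$ and magnitude at most $W$, the vector $(Y_{e,u}(\Omega))_{e,u}$ is negligibly close in each coordinate to a member of the family.*

*Proof.* First remove the points with $\|q\|>e^L$. For such a point,
$$\big|\mathrm{cost}(q,S)-\|q\|^z\big|\le z(2\|q\|)^{z-1}\max_{s\in S}\|s\|.$$
Constants have response zero, so the responses of $q$ are at most $\|q\|^{z-1}$ times a polynomial. By the magnitude bound, the removed points contribute negligibly in total.

Let $q$ be a remaining point with cluster block $y$, and let $j^*$ maximize $|y_j|$ over $j\le B$. Form $q'$ by replacing $y$ with
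$$y'=y_{j^*}e_{j^*}+\sqrt{\|y\|^2-y_{j^*}^2}\;e_{B+1}.$$
Also replace the component of $q$ outside our space by a single coordinate of the same norm.

The distance to $F_g$ depends on $y$ only through $\|y\|$ and $\max_{j\le B}|y_j|$, so it is unchanged. Some orthogonal map fixes $e_{j^*}$ and takes $y$ to $y'$. Applying it to all the $x_{c,i}$ shows that $q$ and $q'$ have equal responses in every cell with $j=j^*$. In all other cells, (10) applies to both $q$ and $q'$. So the replacement has a negligible total effect.

The point $q'$ is specified by $j^*$ and $O(L)$ numbers of absolute value at most $e^L$. Round these numbers and the weight to multiples of $e^{-(z+1)L}$. In this range, costs are $O(e^{zL})$ and are $O(e^{(z-1)L})$-Lipschitz in $q'$, so rounding has a negligible effect. Each weighted point is now described by $O(L^2)$ bits. ∎

*Proof of Proposition 3.1.* Let $n=hK^2M$ be the number of signs. Every coreset is nonempty, so we may assume that $n/L^2$ exceeds a large constant.

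By (11) and Markov's inequality, with probability at least $0.9$ the weights lie in $[1/2,3/2]$ and $\|Y(P_\tau)-\tau\|_1\le n/10$. Suppose such a $\tau$ admits a coreset of size $m$ and magnitude at most $W$. By Lemmas 3.5 and 3.6, $\tau$ is then within $\ell_1$-distance $n/4$ of a member of the family.

A fixed vector is that close to $\tau$ only if its signs agree with $\tau$ in at least $3n/4$ places. This has probability at most $e^{-n/8}$. If $m\le cn/L^2$ for a small constant $c$, a union bound over the family gives probability less than $1/2$. So some $\tau$ with valid weights admits no coreset of this size. ∎

### 3.6 Choosing the Parameters

An input of $k$ distinct points has redundancy $1$, is $\beta$-stable for every $\beta$, and needs $k$ coreset points. Indeed, with fewer points, some center of the zero-cost query is not needed by the coreset. Deleting it leaves the estimate at $0$ while the true cost becomes positive.

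Let $L=\lceil C_z\log(kW/\varepsilon)\rceil$. If $\varepsilon>L^{-11}$, this bound of $k$ already proves both theorems. So assume $\varepsilon\le L^{-11}$. In both proofs, $M$ is the largest power of four not exceeding $(\varepsilon RL^{10})^{-2}$. Proposition 3.1 then gives the lower bound
$$\Omega\big(hK^2\varepsilon^{-2}R^{-2}L^{-22}\big).\tag{12}$$

*Proof of Theorem 2.* Take $z=2$ and $\kappa_0=\min\{\kappa,\lfloor k/14\rfloor\}$. Set
$$B=\Big\lfloor\min\Big\{\frac k{14\sqrt{\kappa_0}},\frac1{\varepsilon^2L^{22}}\Big\}\Big\rfloor,\quad G=\min\{B,\lfloor\sqrt{\kappa_0}\rfloor\},\quad h=\Big\lfloor\frac{\kappa_0}{G^2}\Big\rfloor,\quad R^2=192(B+L).$$
Then $Kh\le B\kappa_0/G\le k/7$ and $\varepsilon R\le L^{-10}$, so (8) holds.

Put $\delta^2=192B/G$. Let $P_0$ consist of $k-7Kh$ single points and $3Kh$ *twins*, a twin being two points at distance $\delta$. Place the singles and twins at distinct negative multiples of $\Lambda$. Let $F_0$ contain every single point and one point of each twin. Then $|F_0|=k-4Kh$ and
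$$\mathrm{cost}(P_0,F_0)=3K^2hM\delta^2\le3NMR^2,$$
so (9) holds.

The instance has exactly $k$ *sites*: the points of $P_0$ and the $Kh$ points $(c\Lambda,Re_j,0,0)$. They are pairwise at least $\delta$ apart. Each carries weight between $KM/2$ and $3KM/2$ within distance $\sqrt2\le\delta/4$. Placing a center on each site gives $\mathrm{OPT}_k\le3K^2hM$. With $k-\kappa_0$ centers, at least $\kappa_0$ sites have no center closer than $\delta/2$. Therefore
$$\mathrm{OPT}_{k-\kappa_0}\ge\kappa_0\cdot\frac{KM}2\cdot\frac{\delta^2}{16}=\frac{6KMB\kappa_0}G\ge6K^2hM.$$
So the redundancy is at most $\kappa_0\le\kappa$.

Since $hG^2\gtrsim\kappa$ and $R^2\lesssim BL$, the bound (12) is $\Omega(\kappa B\varepsilon^{-2}L^{-23})$. The larger of this bound and $k$ gives the theorem. For $\kappa=1$ and a constant $\beta\ge1$, multiply $R^2$ and $\delta^2$ by $\beta$ and enlarge $C_z$. The instance is then $\beta$-stable. ∎

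*Proof of Theorem 3.* We may assume $d\ge8L$. Given $1\le r\le1/\varepsilon$, set
$$R=\max\{\sqrt{2L},\ r/L^{10}\},\qquad B=\lfloor\min\{d/2,\ R^2/2,\ k/5\}\rfloor,$$
$$G=\lfloor\min\{R^z,\ k/(5B)\}\rfloor,\qquad h=\lfloor k/(5K)\rfloor.$$
Take $P_0=\emptyset$ and $F_0=\{0\}$. Conditions (8) and (9) hold, and the instance fits in dimension $B+4L\le d$.

We have $hK\gtrsim k$ and $K\gtrsim\min\{k,dR^z,R^{z+2}\}$. Since $R$ and $r$ agree up to a power of $L$, the bound (12) is
$$k\varepsilon^{-2}\min\{k/r^2,\ d\,r^{z-2},\ r^z\}\cdot L^{-O(1)}.$$
For $k$-means take $r^2=\min\{d,\sqrt k,\varepsilon^{-2}\}$. For $k$-median take $r=\min\{\sqrt d,k^{1/3},\varepsilon^{-1}\}$. ∎

## A Useful Facts

**Fact A.1 (Bernstein's inequality for vectors [Pin94]).** Let $X_l$ be independent mean-zero vectors in a Euclidean space, with $\|X_l\|\le b$ and $\sum_l\mathbb E\|X_l\|^2\le V$. Then
$$\Pr\Big[\Big\|\sum_lX_l\Big\|\ge t\Big]\le2\exp\Big(-\frac{t^2}{2V+2bt/3}\Big).$$

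**Fact A.2 (Symmetrization and chaining [Wai19, Chapters 4 and 5]).** For independent samples $q_l$, independent uniform signs $s_l$ and a class of bounded functions $g$,
$$\mathbb E\sup_g\Big|\sum_l\big(g(q_l)-\mathbb Eg(q_l)\big)\Big|\le2\,\mathbb E\sup_g\Big|\sum_ls_lg(q_l)\Big|.$$
Suppose $V\subset\mathbb R^n$ lies in the ball of radius $\varrho$ about the origin, and is covered by $\mathcal N(\alpha)\ge2$ sets of diameter $\alpha\varrho$ for each $\alpha\in[\varepsilon,1]$, where $\varepsilon\le1/2$. Then
$$\mathbb E\sup_{v\in V}|\langle s,v\rangle|\lesssim\varrho\Big(\varepsilon\sqrt n+\int_\varepsilon^1\sqrt{\log\mathcal N(\alpha)}\,d\alpha\Big).$$

**Fact A.3 (Tail bounds).** For a standard Gaussian vector $x\in\mathbb R^n$,
$$\Pr[|x_1|\ge t]\le2e^{-t^2/2},\qquad\Pr\big[\,\big|\|x\|^2-n\big|\ge2\sqrt{nt}+2t\,\big]\le2e^{-t}.$$
For a uniform unit vector $\theta\in\mathbb R^n$, $\Pr[\theta_1\ge1/2]\le e^{-n/8}$.

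**Fact A.4 (Bernstein's inequality for polynomials).** A real polynomial $p$ of degree at most $n$ satisfies $|p'(0)|\le(n/r)\max_{[-r,r]}|p|$.
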